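\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheoremstyle{athm}{}{}{\itshape}{}{\scshape}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zs}{\z[\tfrac16]}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\arr}{\rightarrow}
\newcommand{\fq}{F^\ast_\q}
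\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\w}{\wedge}

\begin{document}

\title{Fourth homology of $\GL_2$ and a higher Steinberg relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Matsumoto's presentation of the second homology of $\PGL_2(F)$, $F$ an infinite field, to degree four. The Steinberg relation is replaced by an explicit three-parameter relation in $\Lambda^4F^\ast$. If $\M(F)$ is the rational quotient by this relation, there is an exact sequence
$K_5^{(2)}(F)\arr \M(F)\arr H_4(\PGL_2(F),\q)\arr K_4^{(2)}(F)\arr 0$.
The outer terms vanish under the Beilinson--Soul\'e conjecture, and the first map is always zero in positive characteristic. As an application, $H_4(\SL_2(F),\zs)$ is uniquely divisible for algebraically closed $F$. For primes $\ell\ge5$ this gives the Friedlander--Milnor conjecture for $\SL_2$ in degree four and reduces degree five to one explicit family of cycles.
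\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an infinite field. For $m\ge n$ the group $H_n(\GL_m(F),\q)$ is determined by the $K$-groups of $F$, by Suslin's stability theorem \cite{sus85}. Much less is known for small $m$, even for $m=2$. Put $G=\PGL_2(F)$ and $\fq=F^\ast\otimes\q$. Then
\[
H_\ast(\SL_2(F),\q)_{F^\ast}\simeq H_\ast(G,\q),\qquad
H_\ast(\GL_2(F),\q)\simeq H_\ast(G,\q)\otimes\Lambda^\ast \fq ,
\]
so the group to understand is $G$.

In degree two, Matsumoto's theorem \cite{mat} says that the homology comes from the diagonal torus and that the relations are the Steinberg relations:
\[
H_2(G,\q)\simeq \Lambda^2\fq/\langle a\w(1-a)\rangle .
\]
In degree three one has $H_3(G,\q)\simeq K_3(F)^{\ind}\otimes\q$. This goes back to Bloch, Wigner, Dupont--Sah \cite{dup-sah}, Suslin \cite{sus91} and Sah \cite{sah}, and was extended by Elbaz-Vincent \cite{elb} and Mirzaii \cite{mir3}.

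In degree four, $\GL_3$ was treated by Mirzaii \cite{mir4}. For $\GL_2$, the recent work of Kupers, Rudenko and Sierra gives an exact sequence
\[
\Lambda^4\fq\arr H_4(G,\q)\arr K_4^{(2)}(F)\arr 0,
\]
where $K_n^{(i)}(F)$ is the weight $i$ part of $K_n(F)\otimes\q$; see \cite[Prop.~10.5]{krs} and \cite[Lemmas 3.1, 3.2]{ks}. The kernel of the first map is the degree four counterpart of the Steinberg relations. For global fields it is everything, by theorems of Borel--Yang \cite{bor-yang} and Harder \cite{har} which rest on automorphic forms. To our knowledge no generators for it have been given for any general class of fields.

Two conjectures bear on these groups. Here are the cases that concern us; for the second see \cite{mil}, \cite{fri-mis}, \cite{knu}.

\begin{athm}[{\bf Beilinson--Soul\'e Conjecture.}]
$K_n^{(2)}(F)=0$ for $n\ge4$.
\end{athm}

\begin{athm}[{\bf Friedlander--Milnor Conjecture.}]
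If $F$ is algebraically closed and $\ell\ne{\rm char}(F)$ is prime, then $H_n(\SL_2(F),\z/\ell)$ is $\z/\ell$ for $4\mid n$ and is zero otherwise.
\end{athm}

The latter is known for $n\le 3$ (see \cite{sah}, \cite{knu}). Its analogue for $\SL_3(\mathbb{C})$ in degree four is proved in \cite{mir-closed}. The ranges of \cite{gkrw} grow with the rank and do not reach $H_4(\SL_2)$.

The purpose of this paper is to find the missing relation. Call $t=(t_0,t_1,t_2,t_3)\in (F^\ast)^4$ {\it admissible} if $t_0t_1t_2t_3=1$, and $t_i\ne1$, $t_it_j\ne1$ for all $i\ne j$. For $\{j,k,l\}=\{1,2,3\}$ put
\begin{gather*}
a_j=t_0t_j,\qquad b_j=\frac{(1-t_0)(1-t_j)}{(1-t_k^{-1})(1-t_l^{-1})},\\
c_0=\prod_{i=0}^3(1-t_i),\qquad c_j=\frac{(1-t_0t_j)^2(1-t_kt_l)^2}{c_0},
\end{gather*}
and define an element of $\Lambda^4\fq$ by
\begin{equation}\label{omega}
\begin{split}
\omega(t)={}&c_0\w a_1\w a_2\w a_3-c_1\w a_1\w b_2\w b_3\\
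&-c_2\w a_2\w b_3\w b_1-c_3\w a_3\w b_1\w b_2 .
\end{split}
\end{equation}
Let $\M(F)$ be the quotient of $\Lambda^4\fq$ by the span of all $\omega(t)$. Our main result is the following.

\begin{athm}[{\bf Theorem \ref{main}.}]
Let $F$ be an infinite field.
\par {\rm (i)} The diagonal torus induces a map $\M(F)\arr H_4(G,\q)$, which fits into an exact sequence
\[
K_5^{(2)}(F)\arr\M(F)\arr H_4(G,\q)\arr K_4^{(2)}(F)\arr0 .
\]
\par {\rm (ii)} If ${\rm char}(F)>0$, then $H_4(G,\q)\simeq\M(F)\oplus K_4^{(2)}(F)$.
\end{athm}

So $H_4(G,\q)\simeq\M(F)$ whenever the Beilinson--Soul\'e conjecture holds for $F$. This is unconditional for rational function fields in any number of variables over a number field. For a global field it follows that the $\omega(t)$ span $\Lambda^4\fq$.

The relation $\omega(t)$ is the boundary of a cycle $z(t)$, a signed sum of four configurations of six points on $\pp^1$. It also satisfies a distribution formula, as the Steinberg relation does. This has the following consequence for torsion.

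\begin{athm}[{\bf Theorem \ref{closed}.}]
Let $F$ be algebraically closed and let $\ell\ge5$ be a prime different from ${\rm char}(F)$.
\par {\rm (i)} $H_4(\SL_2(F),\zs)$ is uniquely divisible.
\par {\rm (ii)} $H_4(\SL_2(F),\z/\ell)\simeq\z/\ell$.
\par {\rm (iii)} $H_5(\SL_2(F),\z/\ell)$ is generated by the classes of the cycles $z(t)$.
\end{athm}

We do not prove that the classes in (iii) vanish, so the conjecture remains open in degree five. Nor do we treat the primes $2$ and $3$, or show in general that the map $K_5^{(2)}(F)\arr\M(F)$ is zero in characteristic zero.

The strategy is to show that, in degrees at most five and modulo the cycles $z(t)$, the complex of configurations on a line is a retract of the complex of configurations in all projective spaces. The larger complex receives a map from the stable homology, where $K$-theory applies. This complex and that map are versions, allowing degenerate configurations, of Goncharov's bi-Grassmannian complex and flag construction \cite{gon93}; see also \cite{yag}. We simplify plane configurations by adding intersection points, as he does in \cite{gon95}. The seven-point configuration which produces $z(t)$ is the one behind his $22$-term relation for the trilogarithm, and the coordinates $t_i$ come from Gangl's symmetric form of that relation \cite{gan}.

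We fix some notation. The coefficient ring $A$ is $\zs$ or $\q$, and homology has coefficients in $A$ unless others are shown. We write $H_n(\Gamma,\Gamma')$ for the relative homology of a group and a subgroup. By $T\simeq F^\ast$, $N$ and $B$ we mean the diagonal, monomial and upper triangular subgroups of $G$. We write $\SL_2$ and $\GL_m$ for the groups over $F$, and $T_m\subseteq N_m\subseteq\GL_m$ for the diagonal and monomial subgroups.

\section{Configurations of points}

A {\it configuration} of degree $n$ is a sequence $\alpha=(x_0,\dots,x_n)$ of subspaces of dimension at most one in an $F$-vector space. Its {\it rank} is the dimension of their span. We identify configurations which correspond under an isomorphism of their spans. We call $\alpha$ {\it decomposable} if its entries can be divided into two non-empty families whose spans meet in zero. Let $d_i\alpha$ be obtained by omitting $x_i$. Let $d_i'\alpha$ be obtained by omitting $x_i$ and reducing the other entries modulo $x_i$, that is, by projecting from $x_i$.

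\begin{dfn}
Put $D_0=0$. For $n\ge1$ let $D_n$ be the $A$-module generated by the configurations of degree $n$, with the relations that a permutation of the entries acts by its sign and that decomposable configurations are zero. Put
\[
d\alpha=\sum_i(-1)^id_i\alpha,\qquad d'\alpha=\sum_i(-1)^id'_i\alpha,\qquad \partial\alpha=d\alpha-d'\alpha .
\]
\end{dfn}

If $\alpha$ is decomposable, then so are $d_i\alpha$ and $d_i'\alpha$, unless $x_i$ alone is one of the two families. In that case $d_i\alpha=d_i'\alpha$. So $\partial$ is well defined. Operations at different entries commute, so $\partial^2=0$. For indecomposable $\alpha$, the operation $d_i$ preserves the rank and $d_i'$ lowers it by one.

\begin{lem}\label{zero}
A configuration is zero in $D_n$ if two entries coincide, or if all but two entries lie in a hyperplane of the span. In particular $D_n$ is generated by configurations of distinct points whose rank lies between $2$ and $n-1$, and $D_n=0$ for $n\le2$.
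\end{lem}
\begin{proof}
The first case is clear. In the second we may assume that neither of the two entries lies in the hyperplane $H$, as otherwise the configuration is decomposable. Span them by $v$ and $v+h$ with $h\in H$. The linear map which is the identity on $H$ and sends $v$ to $-v-h$ interchanges them. So the configuration equals its negative.
\end{proof}

The configurations of rank two span a subcomplex $C_\ast\subseteq D_\ast$ with differential $d$. We write its generators as $[x_0,\dots,x_n]$, with $x_i\in\pp^1(F)$.

Next we recall Gale duality. Let $\alpha$ be indecomposable, choose vectors spanning its entries, and let $K\subseteq F^{n+1}$ be the space of linear relations among them. The coordinate functions on $K$ form an indecomposable configuration $\alpha^\ast$. The two ranks add up to $n+1$, one has $\alpha^{\ast\ast}=\alpha$, and duality interchanges $d_i$ and $d_i'$. Hence
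\[
\partial(\alpha^\ast)=-(\partial\alpha)^\ast .
\]
Four distinct points of a line form a self-dual configuration. So if $\alpha$ consists of five points of a plane, no three collinear, then $\alpha^\ast$ consists of five distinct points of a line and
\begin{equation}\label{five}
d_i(\alpha^\ast)=d'_i\alpha .
\end{equation}
Recall also that every double transposition of four distinct points of $\pp^1$ is induced by a unique involution in $G$.

\begin{dfn}\label{zdef}
Let $P_0,P_1,P_2,Q_0,Q_1,Q_2$ be distinct points of $\pp^1(F)$. Let $\iota_i\in G$ be the involution which interchanges $P_j$ and $Q_j$ for both $j\ne i$. Put
\begin{align*}
z(P,Q)={}&[P_0,P_1,P_2,Q_0,Q_1,Q_2]-[\iota_0P_0,P_1,P_2,Q_0,Q_1,Q_2]\\
&-[P_0,\iota_1P_1,P_2,Q_0,Q_1,Q_2]-[P_0,P_1,\iota_2P_2,Q_0,Q_1,Q_2].
\end{align*}
Let $Z\subseteq C_5$ be the submodule spanned by these elements.
\end{dfn}

Lemma \ref{special} will show that they are cycles. In a suitable coordinate
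\[
(P_0,P_1,P_2,Q_0,Q_1,Q_2)=(x_0,0,x_1,x_2,\infty,x_3).
\]
Put $t_i=x_{i+1}/x_i$, with indices modulo $4$, and write $z(t)=z(P,Q)$. The six points are distinct exactly when all $t_i$, $t_0t_1$ and $t_0t_3$ differ from $1$. The equation $t_0t_2=1$ says that one involution interchanges all three pairs $P_i,Q_i$. In that case $z(t)=0$, because the first term has an odd automorphism and the others have a repeated point. So $Z$ is spanned by the $z(t)$ with $t$ admissible. For such $t$ each of the four terms consists of six distinct points.

\section{The spectral sequence}

For a non-empty set $X$, let $S_n(X)=\Lambda^{n+1}A[X]$ with the simplicial differential. This is a resolution of $A$. Put $S_\ast=S_\ast(\pp^1(F))$, so that $C_n=(S_n)_G$ for $n\ge2$. The following comparison is standard; compare \cite{wen} and \cite[Lemma 3.1]{ks}.

\begin{lem}\label{rel}
There is a natural isomorphism $H_n(G,N)\simeq H_n(C_\ast)$ for $n\le5$.
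\end{lem}
\begin{proof}
The module $S_0$ is induced from $B$, and $S_1$ is induced from the sign character of $N$. Also $H_\ast(T)\simeq H_\ast(B)$ by \cite[Thm.~1.9]{sus85}. By Shapiro's lemma the inclusion of $\{0,\infty\}$ in $\pp^1(F)$ therefore induces an isomorphism
\[
H_\ast(N)=H_\ast(N,S_\ast(\{0,\infty\}))\arr H_\ast(G,S_{\le1}).
\]
Thus $H_\ast(G,N)=H_\ast(G,S_\ast/S_{\le1})$, and we get a spectral sequence
\[
E^1_{p,q}=\bigoplus H_q(\Gamma,\sgn)\Rightarrow H_{p+q}(G,N),\qquad p\ge2 .
\]
The sum is over the orbits of sets of $p+1$ points, and $\Gamma\subseteq\Sigma_{p+1}$ is the stabilizer. The bottom row is $C_\ast$.

It suffices to show that $E^1_{p,q}=0$ for $q>0$ and $p+q\le5$. Since $6$ is invertible, the only case to check is $(p,q)=(4,1)$ with $\Gamma$ containing an element $g$ of order five. Over $\bar F$ the five points are then equivalent to $\mu_5$, or to $\mathbb{F}_5$ in characteristic five. The map $x\mapsto x^{-1}$, respectively $x\mapsto-x$, gives an even element of $\Gamma$ which inverts $g$. Hence $H_1(\Gamma,\sgn)=0$.
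\end{proof}

We obtain the exact sequence
\begin{equation}\label{long}
\begin{split}
H_5(N)\arr H_5(G)\arr H_5(C_\ast)\overset{\delta}{\arr}H_4(N)&\arr H_4(G)\arr H_4(C_\ast)\\
&\arr H_3(N)\arr H_3(G)\arr H_3(C_\ast).
\end{split}
\end{equation}
For $A=\q$, the group $H_n(N)$ is $\Lambda^n\fq$ if $n$ is even and zero if $n$ is odd.

To compute $\delta$ we need it over more general rings. Let $R$ be a unique factorization domain. Call two points of $\pp^1(R)$ {\it disjoint} if they are distinct modulo every prime ideal. Define $S_\ast(R)$ using sets of pairwise disjoint points. Let $C_\ast(R)$ be the complex of $\PGL_2(R)$-coinvariants of $S_\ast(R)/S_{\le1}(R)$.

\begin{lem}\label{natural}
For $A=\q$ there is a map $\delta\colon H_5(C_\ast(R))\arr\Lambda^4(R^\ast\otimes\q)$, natural for ring homomorphisms, which is the map in \eqref{long} when $R=F$.
\end{lem}
\begin{proof}
Write $G,N,B,T$ for the groups over $R$. The group $G$ is transitive on points and on disjoint pairs, and simply transitive on ordered disjoint triples. So $H_5(C_\ast(R))=H_5(G,S_\ast/S_{\le1})$, which has a connecting map to $H_4(G,S_{\le1})$. There is an exact sequence
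\[
0=H_4(N,\sgn)\arr H_4(B)\arr H_4(G,S_{\le1})\arr H_3(N,\sgn)\arr H_3(B).
\]
The last map is injective, since its composite with $H_3(B)\arr H_3(T)$ is an isomorphism. So $H_4(G,S_{\le1})=H_4(B)$, and we compose with $H_4(B)\arr H_4(T)$.
\end{proof}

\section{The retraction}

Call six points of a plane {\it generic} if no three are collinear. Let $D_5'\subseteq D_5$ be the direct summand spanned by all other configurations of degree five, of any rank. We begin by defining a map $r$ from $D_3$, $D_4$ and $D_5'$ to $C_\ast$.

On $C_\ast$ it is the identity. For five points of a plane put $r(\alpha)=-\alpha^\ast$. For six points of $\pp^3$ put $r(\alpha)=\alpha^\ast$. Finally let $x_0,x_1,x_2$ be distinct points of a line $L$ in a plane, and let $p_0,p_1,p_2$ be distinct points off $L$. For $\{j,k,l\}=\{0,1,2\}$ let $y_j$ be the point where the line $p_kp_l$ meets $L$, and put
\begin{equation}\label{rdef}
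r(x_0,x_1,x_2,p_0,p_1,p_2)=[x_0,x_1,x_2,y_0,y_1,y_2].
\end{equation}
This is alternating in the $x_i$ and in the $p_j$. If the six points contain a second collinear triple, then two entries on the right coincide and the value is zero. So $r$ does not depend on the choice of $L$. By Lemma \ref{zero} we have covered all cases.

\begin{lem}\label{chain}
One has $dr=r\partial$ on $D_4$ and on $D_5'$. Moreover $D_5'$ is stable under duality, and $r(\alpha^\ast)=r(\alpha)$ for $\alpha\in D_5'$.
\end{lem}
\begin{proof}
For five points of a plane, $d\alpha=0$ and the first claim is \eqref{five}. For six points of $\pp^3$, again $d\alpha=0$, and $r\partial\alpha=(d'\alpha)^\ast=d(\alpha^\ast)$.

Let $\alpha=(x,p)$ be as in \eqref{rdef}. The projections from the $x_i$ have a repeated point. The projection from $p_j$ sends $p_k,p_l$ to $y_l,y_k$. So $-d'\alpha$ is the sum of the last three terms of $d[x,y]$. Omitting a $p_j$ gives zero by Lemma \ref{zero}. Omitting $x_i$ gives $\alpha_i=(x_k,x_l,p_0,p_1,p_2)$, and we claim that
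\[
r(\alpha_i)=[x_k,x_l,y_0,y_1,y_2].
\]
If $\alpha_i$ has a collinear triple, both sides vanish. Otherwise its projections from $p_0$ and $p_1$ are isomorphic to $(x_l,x_k,y_1,y_2)$ and $(x_l,x_k,y_0,y_2)$. By \eqref{five}, $\alpha_i^\ast=(x_l,x_k,y_0,y_1,y_2)$, as claimed. Hence $r\partial\alpha=d[x,y]$.

The statement on duality is clear in ranks two and four. In rank three, the complement of a collinear triple of $\alpha\ne0$ is a collinear triple of $\alpha^\ast$. So $D_5'$ is stable, and both sides vanish if the $p_j$ are collinear. Suppose they are not. Let $W$ be the two-dimensional space underlying $L$, and span $x_i$ by $w_i\in W$. The space of relations of $\alpha$ is then identified with $F^3$, the $x_i^\ast$ being the coordinate functions. Embed $W^\vee$ in $(F^3)^\vee$ by evaluation at the $w_i$. Then $p_j^\ast$ is the functional on $W$ with kernel $y_j$. The line $x_k^\ast x_l^\ast$ meets $\pp(W^\vee)$ in the functional with kernel $x_i$. Identifying $\pp(W^\vee)$ with $L$, we get $r(p^\ast,x^\ast)=[y,x]$. Both interchanges of triples are odd, so $r(\alpha^\ast)=[x,y]$.
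\end{proof}

Call seven distinct points of a plane {\it special} if every six of them contain a collinear triple. If $\beta$ is special, then $\partial\beta\in D_5'$.

\begin{lem}\label{special}
If $\beta$ is special, then $r\partial\beta\in dC_6+Z$. Every $z(P,Q)$ is a cycle.
\end{lem}
\begin{proof}
{\bf Case 1}. {\it Four of the points are collinear.} By Lemma \ref{zero} we may assume that $\beta=(x_0,\dots,x_3,p_0,p_1,p_2)$, with the $x_i$ on a line $L$ and the $p_j$ off it. Omitting a $p_j$, or projecting from an $x_i$, gives zero. The remaining terms give
\[
r\partial\beta=d[x_0,x_1,x_2,x_3,y_0,y_1,y_2].
\]
From now on no four of the points are collinear.

{\bf Case 2}. {\it There are two disjoint collinear triples.} Write $\beta=(x_0,x_1,x_2,p_0,p_1,p_2,o)$, and let $u$ be the common point of the two lines. Denote projection from $o$ by a bar. Only the projection from $o$ can be non-zero, so $d'\beta=[\bar x,\bar p]$. The face without $o$ is killed by $r$. By \eqref{rdef}, the faces without $p_j$ and without $x_i$ are sent to
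\[
-[\bar x_0,\bar x_1,\bar x_2,\bar p_k,\bar p_l,\bar u]\quad\text{and}\quad -[\bar x_k,\bar x_l,\bar p_0,\bar p_1,\bar p_2,\bar u]
\]
respectively, where $k<l$ are the two remaining indices. Hence $r\partial\beta=-d[\bar x,\bar p,\bar u]$.

{\bf Case 3}. {\it Any two collinear triples meet.} No point lies in all the triples, so three of them form a triangle. Thus $\beta=(p_0,p_1,p_2,q_0,q_1,q_2,o)$, where the $p_i$ are the vertices, $q_i$ lies on the side opposite $p_i$, and $o$ lies on no side. Let $P_i$, $Q_i$, $W_i$ be the projections from $o$ of $p_i$, $q_i$ and $p_jp_k\cap q_jq_k$. As before $d'\beta=[P,Q]$. The faces without $o$ or without a $q_i$ contain two collinear triples, so $r$ kills them. For the face without $p_0$, formula \eqref{rdef} gives
\[
[P_1,P_2,Q_0,Q_2,Q_1,W_0]=[W_0,P_1,P_2,Q_0,Q_1,Q_2].
\]
The other two faces are obtained by shifting the indices cyclically.

The four lines $p_0p_1$, $p_0p_2$, $p_1p_2$, $q_1q_2$ form a complete quadrilateral. By Desargues' involution theorem, its three pairs of opposite vertices project to pairs in involution. So $W_0=\iota_0P_0$ whenever $P_1,P_2,Q_1,Q_2$ are distinct. If all six points $P_i,Q_i$ are distinct, we conclude that
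\[
r\partial\beta=-z(P,Q).
\]
The only possible coincidences are $Q_i=Q_j$ and $P_i=Q_i$. If $Q_i=Q_j$, all four terms vanish. If, say, $P_0=Q_0$, only the term containing $W_0$ can have distinct entries. Then $\iota_0$ acts on them as a product of three transpositions, so this term vanishes too.

Finally, any six distinct points $P_i,Q_i$ arise in this way. Regard them as lines through $o$, choose non-collinear points $p_i\ne o$ on the lines $P_i$, and put $q_i=p_jp_k\cap Q_i$. By Lemma \ref{chain}, $dz(P,Q)=-r\partial\partial\beta=0$.
\end{proof}

Define a quotient complex $\bar C_\ast$ of $C_\ast$ by
\[
\bar C_n=C_n\ \ (n\le4),\qquad \bar C_5=C_5/(dC_6+Z),\qquad \bar C_n=0\ \ (n\ge6).
\]
Then $H_n(\bar C_\ast)=H_n(C_\ast)$ for $n\le4$. The group $H_5(\bar C_\ast)$ is the quotient of $H_5(C_\ast)$ by the classes of the $z(t)$.

\begin{thm}\label{retract}
The projection $C_\ast\arr\bar C_\ast$ extends to a natural map of complexes $r\colon D_\ast\arr\bar C_\ast$.
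\end{thm}
\begin{proof}
We must define $r$ on generic configurations and show that $r\partial=0$ on $D_6$. We know already that $r\partial$ kills $C_6$ and the special configurations.

{\bf Step 1}. {\it Definition on a generic $\alpha$.} A {\it diagonal point} of $\alpha$ is a point $x=p_1p_2\cap p_3p_4$, where $p_1,\dots,p_4$ are four of its points. Then $\alpha-\partial(x,\alpha)\in D_5'$, and we put
\[
r(\alpha)=r(\alpha-\partial(x,\alpha)).
\]
Let $y=p_1p_2\cap p_3'p_4'$ be another diagonal point on the same secant, and consider $\gamma=(x,y,\alpha)$. Omit a point of $\alpha$ from $\gamma$. If it is not $p_1$ or $p_2$, four collinear points remain. If it is $p_1$, there remain the collinear triples $\{p_2,x,y\}$, $\{x,p_3,p_4\}$, $\{y,p_3',p_4'\}$, which have no common point. The same applies to $p_2$. So all these faces are special, and $d'\gamma\in C_6$. From $\partial\partial\gamma=0$ we see that $x$ and $y$ give the same value of $r(\alpha)$.

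The graph whose vertices are the two-element subsets of a six-element set, joined when disjoint, is connected. Hence $r(\alpha)$ does not depend on $x$. In particular it is alternating, so $r$ is defined on $D_5$. The identity $dr=r\partial$ for $\alpha$ follows from the identity for $\alpha-\partial(x,\alpha)$.

{\bf Step 2}. {\it $r\partial\beta=0$ for seven distinct points $\beta$ of a plane.} Suppose that $\beta$ contains at least two collinear triples. Then either it is special, or it is a generic configuration together with a diagonal point. Both cases are settled.

Suppose next that there is exactly one collinear triple $\{p_1,p_2,p_3\}$. Take two further points $p_4,p_5$ of $\beta$ and put $x=p_1p_2\cap p_4p_5$. Every face of $(x,\beta)$ other than $\beta$ contains at least two collinear triples. So $\partial\partial(x,\beta)=0$ gives $r\partial\beta=0$. If there is no collinear triple, add the intersection of two secants with distinct end points and argue in the same way.

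{\bf Step 3}. {\it $r(\alpha^\ast)=r(\alpha)$ for generic $\alpha$.} For $\beta\in D_6$ put $\phi(\beta)=r((\partial\beta)^\ast)=-r\partial(\beta^\ast)$. This vanishes on boundaries. It vanishes in rank four by Step 2, and on special configurations by Lemmas \ref{chain} and \ref{special}.

Let $\beta=(x,\alpha)$ with $x=p_1p_2\cap p_3p_4$, and let $p_5,p_6$ be the remaining points. Regard the plane as the set of lines through a point $o\in\pp^3$. Lift $x,p_1,p_2$ to points of a line $L$ not containing $o$. Choose distinct planes $\Pi_1,\Pi_2\supseteq L$ not containing $o$, and lift $p_3,p_4$ to $\Pi_1$ and $p_5,p_6$ to $\Pi_2$. Let $\gamma$ consist of $o$ and the seven lifts.

The projection of $\gamma$ from $o$ is $\beta$. The projections from the three points on $L$ have a repeated point. The other four projections contain four collinear points, so they are special or zero. Since $d\gamma$ has rank four and $\phi(\partial\gamma)=0$, we get $\phi(\beta)=0$. But $\alpha-\partial\beta\in D_5'$, so
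\[
r(\alpha^\ast)=r((\alpha-\partial\beta)^\ast)=r(\alpha-\partial\beta)=r(\alpha).
\]

{\bf Step 4}. Now $r$ is invariant under duality on all of $D_5$, so $r\partial(\beta^\ast)=-r\partial\beta$ on $D_6$. The remaining ranks four and five are dual to ranks three and two. This completes the proof.
\end{proof}

\section{Flags and $K$-theory}

Let $W$ be a vector space of dimension $m$, and let $\Fl(W)$ be its set of complete flags $0=\FF_0\subset\dots\subset\FF_m=W$. Following \cite{gon93}, define $\rho\colon S_n(\Fl(W))\arr D_n$ by
\[
\rho(\FF^0,\dots,\FF^n)=\sum_{1\le j_0,\dots,j_n\le m}
\Big((\FF^0_{j_0},\dots,\FF^n_{j_n})\ \text{modulo}\ \FF^0_{j_0-1}+\dots+\FF^n_{j_n-1}\Big).
\]
We make no assumption of general position.

\begin{lem}\label{flags}
{\rm (i)} $\rho$ is a $\PGL(W)$-invariant map of complexes.
\par {\rm (ii)} It vanishes on tuples of coordinate flags of a fixed basis.
\par {\rm (iii)} On tuples of flags passing through a fixed subspace $W'$, it is the sum of the maps $\rho$ for $W'$ and $W/W'$.
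\par {\rm (iv)} For $m=1$ it is zero, and for $m=2$ it is the projection $S_\ast\arr C_\ast$.
\end{lem}
\begin{proof}
Applying $d_i'$ to a term gives the same result as applying $d_i$ to the term with $j_i$ increased by one. So for $d_i-d_i'$ the sum over $j_i$ telescopes. One end term is $\rho$ of the tuple without $\FF^i$. The other lies in the zero space. This proves (i). In (ii), every term is decomposable or has a repeated entry. In (iii), a term with $j_i\le\dim W'<j_{i'}$ for some $i,i'$ has $i$-th entry zero, and the other terms form the two sums. For (iv), note that terms of rank at most one vanish.
\end{proof}

Let $W$ be a projective representation of a group $\Gamma$. Suppose that a subgroup $\Gamma'$ preserves a non-empty set $X\subseteq\Fl(W)$ such that $\rho$ vanishes on $S_\ast(X)$. Since $S_\ast(X)$ and $S_\ast(\Fl(W))$ are resolutions of $A$, we get a map
\[
\rho_W\colon H_n(\Gamma,\Gamma')\arr H_n(D_\ast).
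\]
It is unchanged when $X$ is replaced by a larger set with the same properties. We use two choices of $X$. The first is the set of coordinate flags, when $\Gamma'$ acts by monomial matrices. The second is a single flag fixed by $\Gamma'$. The choice of that flag does not matter, because $\rho$ vanishes on $S_\ast(X)$ for any set $X$ of two flags.

By Lemma \ref{flags}(iii), $\rho_W$ is additive in short exact sequences when $\Gamma'$ fixes a flag. The same lemma shows that the maps for $(\GL_m,N_m)$ are compatible with stabilization. So we obtain
\[
\rho\colon H_n(\GL)\arr H_n(\GL,N_\infty)\arr H_n(D_\ast).
\]
By additivity, $\rho$ kills all products of classes of positive degree in $H_\ast(\GL)$. For $V=F^2$, the map $r\rho_V\colon H_n(G,N)\arr H_n(\bar C_\ast)$ is the isomorphism of Lemma \ref{rel} followed by the projection.

In the rest of this section $A=\q$, and $T'$ is the diagonal torus of $\SL_2$.

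\begin{lem}\label{index}
Let $W$ be an algebraic representation of $\SL_2$ with weights $m_1,\dots,m_s$. For $n\le5$, on $H_n(\SL_2,T')$,
\[
\rho_W=\tfrac12(m_1^2+\dots+m_s^2)\,\rho_V .
\]
\end{lem}
\begin{proof}
Both sides are additive, and the Grothendieck ring of algebraic representations is $\z[V]$. So we must show that $\rho_{V^{\otimes j}}=j2^{j-1}\rho_V$.

Let $W_1,W_2$ be tensor powers of $V$, viewed as projective representations of $G$. We claim that on $H_n(G\times G,N\times N)$
\[
\rho_{W_1\boxtimes W_2}=\dim W_2\cdot\rho_{W_1}\circ{\rm pr}_1+\dim W_1\cdot\rho_{W_2}\circ{\rm pr}_2 .
\]
By additivity this holds on the images of $H_n(G\times T,T\times T)$ and $H_n(T\times G,T\times T)$. The map $H_\ast(T)\arr H_\ast(N)$ is onto, and so is $H_\ast(G,T)\arr H_\ast(G,N)$. By the K\"unneth theorem, the quotient of $H_n(G\times G,N\times N)$ by the two images therefore embeds in
\[
\bigoplus_{a+b=n}H_a(G,N)\otimes H_b(G,N).
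\]
This is zero for $n\le5$, since $H_a(G,N)=0$ for $a\le2$. The claim follows. Now restrict to the diagonal and use induction on $j$.
\end{proof}

We identify $K_n(F)\otimes\q$ with the primitive part of $H_n(\GL)$. It maps isomorphically onto the quotient of $H_n(\GL)$ by products. The Adams operation $\psi^e$ acts on $K_n^{(i)}(F)$ by $e^i$. It is induced by an H-map of $B\GL^+$, whose restriction to $B\GL_m$ is given by the $e$-th Adams operation of the standard representation \cite{hil}, \cite{kra}, \cite{sou}.

\begin{prp}\label{weight}
The map $r\rho\colon K_5^{(2)}(F)\arr H_5(\bar C_\ast)$ is surjective.
\end{prp}
\begin{proof}
The groups $H_5(G,T)$ and $H_5(G,N)$ are the coinvariants of $H_5(\SL_2,T')$ under $F^\ast/F^{\ast2}$, and of $H_5(G,T)$ under $N/T$, respectively. So every element of $H_5(\bar C_\ast)$ has the form $r\rho_V(y)$ with $y\in H_5(\SL_2,T')$.

Let $\iota\colon\SL_2\arr\GL_3$ be the embedding on the first and third coordinates. On $T'$ the representation $\Sym^2$ is the composite of $\iota$ with squaring, and squaring acts on $H_4(T')$ by $16$. Hence
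\[
\Sym^2_\ast(y)-16\,\iota_\ast(y)\in H_5(\GL_3,T_3)
\]
has zero boundary, and comes from some $x\in H_5(\GL_3)$. Let $\xi\in K_5(F)\otimes\q$ be the class of $x$ modulo products.

Write the $e$-th Adams operation of the standard representation of $\GL_3$ as $W^+-W^-$. Then $\psi^e\xi$ is the class of $W^+_\ast x-W^-_\ast x$ modulo products. Pulled back by $\Sym^2$ and by $\iota$, this virtual representation has non-zero weights $\pm2e$ and $\pm e$ respectively. So Lemma \ref{index} gives
\[
\rho(\psi^e\xi)=(4e^2-16e^2)\rho_V(y)=-12e^2\rho_V(y)
\]
for all $e\ge1$. Comparing coefficients of $e^2$, the weight two component of $\xi$ is sent by $\rho$ to $-12\rho_V(y)$.
\end{proof}

\section{The boundary of $z(t)$}

In this section $A=\q$. Let $R$ be the localization of $\z[t_0^{\pm1},\dots,t_3^{\pm1}]/(t_0t_1t_2t_3-1)$ at the seven elements $1-t_i$ and $1-t_0t_j$. Let $E$ be its field of fractions and put $U=R^\ast\otimes\q$. We write $U$ additively, and let $\{x\}$ denote the class of a unit $x$. Put
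\[
u_i=\tfrac12\{t_i\},\qquad s_i=\{1-t_i\}-u_i,\qquad s_{ij}=\{1-t_it_j\}-u_i-u_j .
\]
Throughout this section $\{j,k,l\}=\{1,2,3\}$. Then $\sum u_i=0$ and $s_{0j}=s_{kl}$. The classes of the functions in \eqref{omega} are
\begin{equation}\label{basis}
a_j=2(u_0+u_j),\quad b_j=s_0+s_j-s_k-s_l,\quad c_0=\sum s_i,\quad c_j=4s_{0j}-c_0 .
\end{equation}
These ten elements form a basis of $U$. Let $U_0$ be the span of the $a_j$ and $b_j$.

\begin{lem}\label{steinberg}
The kernel $\RR$ of $\Lambda^2U\arr K_2(E)\otimes\q$ is spanned by the elements
\begin{align}
&b_k\w c_j+b_j\w b_l+a_j\w a_l,\label{R1}\\
&a_j\w(c_0+c_j),\label{R2}\\
&a_j\w c_0+a_k\w b_l+a_l\w b_k,\label{R3}\\
&\pi=a_1\w b_1+a_2\w b_2+a_3\w b_3.\label{R4}
\end{align}
\end{lem}
\begin{proof}
The Steinberg relations for $t_i$ and $t_0t_j$ show that $u_i\w s_i$ and \eqref{R2} lie in $\RR$. The elements \eqref{R3} and \eqref{R4} span the same space as the four elements $u_i\w s_i$. For $x=(1-t_i)/(1-t_{i'}^{-1})$ we have $1-x=(1-t_it_{i'})/(1-t_{i'})$. Modulo the previous relations, $\{x\}\w\{1-x\}$ equals
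\[
\theta_{ii'}=(s_i-s_{i'})\w s_{ii'}-s_i\w s_{i'}-u_i\w u_{i'} .
\]
By \eqref{basis}, the element \eqref{R1} is $4(\theta_{0j}+\theta_{kl})$.

Conversely let $\eta\in\RR$. Along the divisor $t_0t_j=1$, the only basis element with non-zero order is $c_j$. The elements $a_j,b_k,b_l$ restrict to zero there, and the remaining six stay independent. The tame symbol of $\eta$ vanishes, so $c_j$ occurs in $\eta$ only multiplied by $a_j,b_k,b_l$. Using \eqref{R1} and \eqref{R2} we can therefore remove $c_1,c_2,c_3$ in turn.

Now $\eta$ involves only the $u_i$ and $s_i$. The tame symbol along $t_i=1$ shows in the same way that $s_i$ occurs only in $u_i\w s_i$. After removing these terms, $\eta$ involves only the $u_i$. It is then zero, as one sees by applying $d\log\w d\log$.
\end{proof}

\begin{lem}\label{unique}
Let $\eta\in\Lambda^4U$ be annihilated by $f\w f'$ for all alternating two-forms $f,f'$ on $U$ which vanish on $\RR$. Then $\eta$ is a rational multiple of $\omega$.
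\end{lem}
\begin{proof}
The hypothesis says that the contraction of $\eta$ with any such $f$ lies in $\RR$. Label the edges of the complete graph on $\{0,1,2,3\}$ by $e_{0j}=a_j$ and $e_{kl}=b_j$. By Lemma \ref{steinberg}, $c_m$ occurs in elements of $\RR$ only multiplied by an edge through $m$, and $\RR\cap\Lambda^2U_0=\q\pi$. So if $v$ is a basis element other than an edge through $m$, the contraction of $\eta$ with the dual basis pair $(c_m,v)$ lies in $\RR$. Below, $\{m,n,p,q\}=\{0,1,2,3\}$.

Suppose that a monomial $c_m\w c_n\w c_p\w v$ occurs in $\eta$. Contracting with any two of the $c$'s shows that $v$ is an edge through $m$, $n$ and $p$, which is impossible. So the contraction with $(c_m,c_n)$ is a multiple of $\pi$. If it is non-zero, then $c_m\w c_n\w e_{mp}\w e_{nq}$ occurs in $\eta$. Contracting with $(c_m,e_{nq})$ gives an element of $\RR$ containing $c_n\w e_{mp}$, again impossible. Thus
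\[
\eta=\sum_m c_m\w\eta_m+\eta',\qquad \eta_m\in\Lambda^3U_0,\quad \eta'\in\Lambda^4U_0 .
\]
If $v$ is an edge not through $m$, the contraction of $\eta_m$ with $v$ is a multiple of $\pi$ not involving $v$. So it is zero, and $\eta_m$ is a multiple of the product of the three edges through $m$. Hence
\[
\eta=\lambda_0\,c_0\w a_1\w a_2\w a_3+\sum\lambda_j\,c_j\w a_j\w b_k\w b_l+\eta',
\]
where $(j,k,l)$ runs over the cyclic orderings.

Let $\epsilon_0$ change the signs of all the $a_j$, and let $\epsilon_j$ change the signs of $a_k,b_k,a_l,b_l$. These commuting involutions of $U$ preserve $\RR$. The four displayed monomials are odd under $\epsilon_0$ and even under $\epsilon_1,\epsilon_2,\epsilon_3$. A monomial in $\Lambda^4U_0$ which is even under $\epsilon_1,\epsilon_2,\epsilon_3$ has the form $a_j\w b_j\w a_k\w b_k$, and so is even under $\epsilon_0$. Therefore $\eta'$ satisfies the hypothesis by itself.

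By \eqref{R1}--\eqref{R3}, every two-form on $U_0$ which kills $\pi$ extends to one on $U$ which kills $\RR$. So contraction with $\eta'$ maps a hyperplane of $\Lambda^2U_0^\vee$ into $\q\pi$, and has rank at most two. For a non-zero four-form this rank is at least six. Hence $\eta'=0$.

Finally choose $f$ vanishing on $\RR$ with $f(a_2,a_3)=f(a_2,b_3)=1$, and with all other values on pairs of basis elements of $U_0$ zero. By \eqref{R3} and \eqref{R1} we have $f(c_0,a_1)=f(c_2,b_1)=1$. Evaluating $f\w f$ on $\eta$ gives $\lambda_0+\lambda_2=0$. By cyclic symmetry $\lambda_j=-\lambda_0$ for all $j$.
\end{proof}

\begin{prp}\label{boundary}
There is a rational number $\lambda$ such that $\delta(z(t))=\lambda\,\omega(t)$ for every infinite field $F$ and every admissible $t$.
\end{prp}
\begin{proof}
The formula of Definition \ref{zdef} makes sense over $R$, and each of its terms consists of pairwise disjoint points. It gives a cycle in $C_5(R)$, since $C_4(R)\arr C_4(E)$ is injective. Let $\eta\in\Lambda^4U$ be its image under the map of Lemma \ref{natural}. An admissible $t$ is a homomorphism $R\arr F$, so it suffices to show that $\eta\in\q\omega$.

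By \eqref{long}, $\eta$ maps to zero in $H_4(\PGL_2(E))$. A two-form $f$ on $U$ vanishing on $\RR$ extends to a linear form on $K_2(E)\otimes\q$. Through the adjoint representation this defines a class in $H^2(\PGL_2(E),\q)$, whose restriction to the torus is a non-zero multiple of $f$ on $\Lambda^2U$. Cup products of these classes vanish on $\eta$, so Lemma \ref{unique} applies.
\end{proof}

\section{The presentation theorem}

We use two known results. The first is the isomorphism
\begin{equation}\label{K4}
H_4(G,N;\q)\simeq K_4^{(2)}(F)
\end{equation}
of \cite[Prop.~10.5(v)]{krs}, in the form given by \cite[Lemma 3.1]{ks}. The second concerns a number field $F$. There $\Lambda^4\fq\arr H_4(G,\q)$ is zero \cite{bor-yang}, \cite[Lemma 3.4]{ks}. Also $K_4(F)\otimes\q=0$ and $K_5(F)\otimes\q=K_5^{(3)}(F)$ \cite{bor}, \cite{sou}.

\begin{thm}\label{main}
Let $F$ be an infinite field.
\par {\rm (i)} The diagonal torus induces a map $\M(F)\arr H_4(G,\q)$, which fits into an exact sequence
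\[
K_5^{(2)}(F)\arr\M(F)\arr H_4(G,\q)\arr K_4^{(2)}(F)\arr0 .
\]
\par {\rm (ii)} If ${\rm char}(F)>0$, then $H_4(G,\q)\simeq\M(F)\oplus K_4^{(2)}(F)$.
\end{thm}
\begin{proof}
(i) Take $A=\q$. By \eqref{long} and \eqref{K4} the sequence
\[
H_5(\bar C_\ast)\overset{\delta}{\arr}\Lambda^4\fq/\delta(Z)\arr H_4(G)\arr K_4^{(2)}(F)\arr0
\]
is exact. By Proposition \ref{weight} its first term may be replaced by $K_5^{(2)}(F)$. It remains to show that the number $\lambda$ of Proposition \ref{boundary} is not zero. If it were, then $\delta(Z)=0$ for every $F$. Since $K_5^{(2)}(\q)=0$, the non-zero group $\Lambda^4(\q^\ast\otimes\q)$ would embed in $H_4(\PGL_2(\q))$. This contradicts the result on number fields just recalled.

(ii) The map $\delta r\rho\colon K_5^{(2)}(F)\arr\M(F)$ is natural in $F$. In characteristic $p$ the Frobenius endomorphism acts on $K$-theory as $\psi^p$ \cite{hil}, \cite{kra}. So it acts by $p^2$ on the source and by $p^4$ on the target, and the map is zero.
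\end{proof}

\begin{cor}
{\rm (i)} If $K_4^{(2)}(F)=K_5^{(2)}(F)=0$, then $H_4(G,\q)\simeq\M(F)$ and
\[
H_4(\GL_2,\q)\simeq\Lambda^4\fq\oplus(K_2(F)\otimes\Lambda^2\fq)\oplus(K_3(F)^{\ind}\otimes\fq)\oplus\M(F).
\]
This applies to every purely transcendental extension of a number field.
\par {\rm (ii)} If $F$ is a global field, then $\Lambda^4\fq$ is spanned by the elements $\omega(t)$.
\par {\rm (iii)} For every infinite field there is an exact sequence
\[
0\arr H_5(G,\q)\arr H_5(C_\ast)\overset{\delta}{\arr}\Lambda^4\fq ,
\]
where $A=\q$. Modulo the cycles $z(t)$, the middle term is a quotient of $K_5^{(2)}(F)$.
\end{cor}
\begin{proof}
(i) Combine the theorem with the descriptions of $H_2(G,\q)$ and $H_3(G,\q)$ recalled in the introduction. For the last sentence, the localization sequence gives $K_n^{(2)}(F(x))=K_n^{(2)}(F)$ for $n\ge3$, because $K_{n-1}^{(1)}$ of a field vanishes \cite{sou}.

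(ii) For number fields this is immediate. For function fields, the positive-degree rational homology of $\SL_2$ over the ring of $S$-integers is concentrated in degree $|S|$ \cite{har}. Passing to the limit gives $H_4(G,\q)=0$, and we apply Theorem \ref{main}(ii).

(iii) This is \eqref{long} together with Proposition \ref{weight}.
\end{proof}

\section{Algebraically closed fields and the Friedlander--Milnor conjecture}

In this section $F$ is algebraically closed and $A=\zs$. The map $\SL_2\arr G$ is then surjective with kernel of order at most two. So it induces an isomorphism on homology, and also on homology relative to the monomial subgroups.

\begin{lem}\label{distribution}
The subgroup of $\Lambda^4\fq$ generated by the elements $\omega(t)$ is a $\q$-subspace.
\end{lem}
\begin{proof}
In characteristic $p$ we have $\omega(t)=p^4\omega(t^{1/p})$. For a prime $\ell\ne{\rm char}(F)$ we claim that
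\begin{equation}\label{dist}
\omega(t)=\ell\sum_{t'}\omega(t'),
\end{equation}
where $t'$ runs over the $\ell^3$ quadruples with product $1$ such that $(t_i')^\ell=t_i$. All of them are admissible.

For $x\ne0,1$ put $s(x)=\{1-x\}-\frac12\{x\}\in\fq$. Then $\sum_{y^\ell=x}s(y)=s(x)$, and $a_j(t')=a_j(t)/\ell$ in $\fq$. By \eqref{basis}, the first term of $\omega$ is the sum of the four elements $s(t_i)\w a_1\w a_2\w a_3$. Summation over $t'$ multiplies each of them by $\ell^2\cdot\ell^{-3}$.

For the other terms, note that $b_k\w b_l=-2(s_0-s_j)\w(s_k-s_l)$. So $c_j\w b_k\w b_l$ is a linear combination of elements $s(\chi_1)\w s(\chi_2)\w s(\chi_3)$. Here $(\chi_1,\chi_2,\chi_3)$ consists either of three distinct $t_i$, or of $t_0t_j$, one of $t_0,t_j$, and one of $t_k,t_l$. In both cases it is a basis of the character group of the torus $t_0t_1t_2t_3=1$. So the $\chi_i(t')$ run independently through the $\ell$-th roots of the $\chi_i(t)$, and summation reproduces the element. The factor $a_j$ contributes $\ell^{-1}$. This proves \eqref{dist}.
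\end{proof}

\begin{lem}\label{divisible}
The groups $H_3(C_\ast)$ and $H_4(C_\ast)$ are uniquely divisible, and $H_5(\bar C_\ast)$ is divisible.
\end{lem}
\begin{proof}
Let $\ell\ge5$ be a prime. The natural map
\[
H_\ast(T_\infty,\z/\ell)_{\Sigma_\infty}\arr H_\ast(\GL,\z/\ell)
\]
is bijective. For $\ell\ne{\rm char}(F)$ this is Suslin's theorem \cite{sus83}, \cite{sus84}. For $\ell={\rm char}(F)$ both sides vanish in positive degrees, since the higher $K$-groups of a perfect field are uniquely $\ell$-divisible \cite{hil}, \cite{kra}.

The homology $H_\ast(F^\ast,\z/\ell)$ is concentrated in even degrees. So $H_\ast(T_m,\z/\ell)$ is a sum of $\Sigma_m$-modules induced from trivial modules of Young subgroups. The mod $\ell$ homology of these subgroups vanishes in degrees strictly between $0$ and $2\ell-3$ \cite{nak}. Hence $H_n(T_\infty,\z/\ell)_{\Sigma_\infty}$ surjects onto $H_n(N_\infty,\z/\ell)$ for $n\le6$. It follows that $H_n(\GL,N_\infty;\z/\ell)=0$ for $n\le6$, and therefore that $H_n(\GL,N_\infty)$ is uniquely divisible for $n\le5$.

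By Theorem \ref{retract} and Lemma \ref{flags}, for $n\le5$ the projection $H_n(C_\ast)\arr H_n(\bar C_\ast)$ factors as
\[
H_n(C_\ast)\simeq H_n(\SL_2,\SL_2\cap N_2)\arr H_n(\GL,N_\infty)\overset{r\rho}{\arr}H_n(\bar C_\ast).
\]
This projection is bijective for $n\le4$ and surjective for $n=5$. The lemma follows.
\end{proof}

\begin{thm}\label{closed}
Let $F$ be algebraically closed and let $\ell\ge5$ be a prime different from ${\rm char}(F)$.
\par {\rm (i)} $H_4(\SL_2(F),\zs)$ is uniquely divisible.
\par {\rm (ii)} $H_4(\SL_2(F),\z/\ell)\simeq\z/\ell$.
\par {\rm (iii)} $H_5(\SL_2(F),\z/\ell)\simeq H_5(C_\ast)/\ell$, and this group is generated by the classes of the cycles $z(t)$.
\end{thm}
\begin{proof}
Let $\mu$ be the group of roots of unity. Since $F^\ast\simeq\mu\times\fq$, we have $H_n(T)=H_n(\mu)\oplus\Lambda^n\fq$ for $n>0$. Inversion acts on $H_{2j-1}(\mu)\simeq\mu\otimes A$ by $(-1)^j$, and $H_{2j}(\mu)=0$ for $j>0$. So
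\[
H_3(N)=H_3(\mu),\qquad H_4(N)=\Lambda^4\fq,\qquad H_5(N)=0 .
\]

The map $H_3(\mu)\arr H_3(G)$ is injective, as in the Bloch--Wigner theorem. Indeed, suppose that a class from $H_3(\mu_{\ell^j})$ dies in $G$. Then it dies over a finitely generated subring of $F$ containing $1/\ell$ and $\mu_{\ell^j}$, and so over a finite residue field $\mathbb{F}_q$. The Sylow $\ell$-subgroup of $\PGL_2(\mathbb{F}_q)$ is cyclic, and its normalizer acts trivially on its third homology. So that homology injects, and the class is zero.

Now \eqref{long} breaks into exact sequences
\begin{gather*}
0\arr H_5(G)\arr H_5(C_\ast)\arr\im(\delta)\arr0,\\
0\arr\Lambda^4\fq/\im(\delta)\arr H_4(G)\arr H_4(C_\ast)\arr0,\\
0\arr H_3(\mu)\arr H_3(G)\arr H_3(C_\ast).
\end{gather*}
The group $\delta(Z)$ is divisible by Proposition \ref{boundary} and Lemma \ref{distribution}. The quotient $\im(\delta)/\delta(Z)$ is divisible by Lemma \ref{divisible}. So $\im(\delta)$ is a $\q$-subspace of $\Lambda^4\fq$. The second sequence and Lemma \ref{divisible} now give (i).

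By (i), $H_4(G,\z/\ell)$ is the subgroup of $H_3(G)$ killed by $\ell$. This is $\z/\ell$ by the third sequence, which proves (ii).

Again by (i), $H_5(G,\z/\ell)=H_5(G)/\ell$. Since $\im(\delta)$ is uniquely divisible, the first sequence identifies this with $H_5(C_\ast)/\ell$. The quotient of $H_5(C_\ast)$ by the classes of the $z(t)$ is divisible, so these classes generate modulo $\ell$.
\end{proof}

\begin{cor}
Let $\ell\ge5$. The Friedlander--Milnor conjecture for $\SL_2(F)$ holds in degree four. It holds in degree five if and only if every $z(t)$ is divisible by $\ell$ in $H_5(C_\ast)$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{bor}
Borel, A. Stable real cohomology of arithmetic groups.
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 7} (1974), 235--272.

\bibitem{bor-yang}
Borel, A., Yang, J. The rank conjecture for number fields.
Math. Res. Lett. {\bf 1} (1994), 689--699.

\bibitem{dup-sah}
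Dupont, J. L., Sah, C. Scissors congruences. II.
J. Pure Appl. Algebra {\bf 25} (1982), 159--195.

\bibitem{elb}
Elbaz-Vincent, P. The indecomposable $K_3$ of rings and homology of $\SL_2$.
J. Pure Appl. Algebra {\bf 132} (1998), 27--71.

\bibitem{fri-mis}
Friedlander, E. M., Mislin, G. Cohomology of classifying spaces of complex Lie groups and related discrete groups.
Comment. Math. Helv. {\bf 59} (1984), 347--361.

\bibitem{gkrw}
Galatius, S., Kupers, A., Randal-Williams, O. $E_\infty$-cells and general linear groups of infinite fields. arXiv:2005.05620.

\bibitem{gan}
Gangl, H. Functional equations for higher logarithms.
Selecta Math. (N.S.) {\bf 9} (2003), 361--377.

\bibitem{gon93}
Goncharov, A. B. Explicit construction of characteristic classes.
I. M. Gelfand Seminar, Adv. Soviet Math. {\bf 16}, Part 1 (1993), 169--210.

\bibitem{gon95}
Goncharov, A. B. Geometry of configurations, polylogarithms, and motivic cohomology.
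Adv. Math. {\bf 114} (1995), 197--318.

\bibitem{har}
Harder, G. Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern.
Invent. Math. {\bf 42} (1977), 135--175.

\bibitem{hil}
Hiller, H. $\lambda$-rings and algebraic $K$-theory.
J. Pure Appl. Algebra {\bf 20} (1981), 241--266.

\bibitem{knu}
Knudson, K. P. Homology of linear groups. Progress in Mathematics, 193, Birkh\"auser, 2001.

\bibitem{kra}
Kratzer, C. $\lambda$-structure en $K$-th\'eorie alg\'ebrique.
Comment. Math. Helv. {\bf 55} (1980), 233--254.

\bibitem{krs}
Kupers, A., Rudenko, D., Sierra, I. The Goncharov Lie coalgebra of a field. arXiv:2606.23863.

\bibitem{ks}
Kupers, A., Sierra, I. The stable rank conjecture of Rognes is false. arXiv:2612.31285.

\bibitem{mat}
Matsumoto, H. Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es.
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 2} (1969), 1--62.

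\bibitem{mil}
Milnor, J. On the homology of Lie groups made discrete.
Comment. Math. Helv. {\bf 58} (1983), 72--85.

\bibitem{mir-closed}
Mirzaii, B. Homology of $\GL_n$ over algebraically closed fields.
J. London Math. Soc. (2) {\bf 76} (2007), 605--621.

\bibitem{mir4}
Mirzaii, B. Homology of $\GL_n$: injectivity conjecture for $\GL_4$.
Math. Ann. {\bf 340} (2008), 159--184.

\bibitem{mir3}
Mirzaii, B. Third homology of general linear groups.
J. Algebra {\bf 320} (2008), 1851--1877.

\bibitem{nak}
Nakaoka, M. Decomposition theorem for homology groups of symmetric groups.
Ann. of Math. (2) {\bf 71} (1960), 16--42.

\bibitem{sah}
Sah, C. Homology of classical Lie groups made discrete. III.
J. Pure Appl. Algebra {\bf 56} (1989), 269--312.

\bibitem{sou}
Soul\'e, C. Op\'erations en $K$-th\'eorie alg\'ebrique.
Canad. J. Math. {\bf 37} (1985), 488--550.

\bibitem{sus83}
Suslin, A. A. On the $K$-theory of algebraically closed fields.
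Invent. Math. {\bf 73} (1983), 241--245.

\bibitem{sus84}
Suslin, A. A. On the $K$-theory of local fields.
J. Pure Appl. Algebra {\bf 34} (1984), 301--318.

\bibitem{sus85}
Suslin, A. A. Homology of $\GL_n$, characteristic classes and Milnor $K$-theory.
Proc. Steklov Inst. Math. (1985), no. 3, 207--225.

\bibitem{sus91}
Suslin, A. A. $K_3$ of a field and the Bloch group.
Proc. Steklov Inst. Math. (1991), no. 4, 217--239.

\bibitem{wen}
Wendt, M. Homology of $\SL_2$ over function fields I: parabolic subcomplexes. arXiv:1404.5825.

\bibitem{yag}
Yagunov, S. On the homology of $\GL_n$ and the higher pre-Bloch groups.
Canad. J. Math. {\bf 52} (2000), 1310--1338.

\end{thebibliography}
\end{document}
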